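\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\fy}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\te}{\theta}
\newcommand{\s}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
\newcommand{\LR}[1]{\langle #1\rangle}
\newcommand{\dist}{\operatorname{dist}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}
\subjclass{Primary 35L71; Secondary 35B40, 35B35, 37L15}
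\keywords{Nonlinear Klein-Gordon equation, solitons, blow-up, generic behavior, instability}
\title[Generic dichotomy for damped Klein-Gordon]{Generic dichotomy of global dynamics for the damped cubic Klein-Gordon equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the focusing cubic Klein-Gordon equation with any positive damping in two and three dimensions, without restriction on the size or the symmetry of solutions. We prove that an open and dense set of data in the energy space leads either to blow-up or to exponential decay. The same holds almost surely for Gaussian perturbations of any regular data. The soliton resolution is open in these dimensions, so the difficulty is to destabilize solutions that might wander forever among different multi-solitons. We show that the path of every global solution up to time $t$ has length at most a power of $\log t$. We then show that the linearized wave flow along it preserves positivity on long time intervals, up to errors much smaller than the coupling between the solitons. For strong damping we deduce a complete classification along lines in a positive direction, with the ground state at both ends of each interval of decay.
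\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper is about arbitrarily large solutions of the damped Klein-Gordon equation
\begin{equation}\label{KG}
 \ddot u+2\al\dot u-\Delta u+u=u^3,\qquad u(t,x):\R^{1+N}\to\R,
\end{equation}
where $N\in\{2,3\}$ and $\al>0$ is any constant. Put $\vec u:=(u,\dot u)$ and $\cH^s:=H^s(\R^N)\times H^{s-1}(\R^N)$. Since $H^1\subset L^6$, the equation generates a local flow on the energy space $\cH:=\cH^1$. The energy
\[
 E(\vec u):=J(u)+\tfrac12\|\dot u\|_2^2,\qquad J(u):=\tfrac12\|u\|_{H^1}^2-\tfrac14\|u\|_4^4,
\]
is dissipated according to
\begin{equation}\label{diss}
 \p_tE(\vec u)=-2\al\|\dot u\|_2^2.
\end{equation}
The behavior for $t>0$ divides the initial data in $\cH$ into three sets:
\begin{itemize}
\item $\cD$, where the solution is global and tends to $0$ in $\cH$ (then it does so exponentially);
\item $\cB$, where the solution blows up in finite time;
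\item $\cT$, where the solution is global and does not tend to $0$.
\end{itemize}
The set $\cT$ contains all non-zero stationary solutions. Among them are the positive radial ground state $Q$, infinitely many radial excited states \cite{BL}, and non-radial states \cite{MPW,AMPW}.

Two questions about this partition have driven the subject. The first is the {\it soliton resolution conjecture}, which predicts that solutions from $\cT$ split into stationary solutions moving away from each other. Along sequences of times this goes back to Feireisl \cite{F}; see also \cite{LZ}. In the full limit it was proved by Burq, Raugel and Schlag \cite{BRS} for radial solutions, and by C\^ote, Martel and Yuan \cite{CMY} on the line. For $N\ge2$ without symmetry it is open. Convergence is known when a single, at most mildly degenerate, stationary solution appears \cite{CY}, and there is a detailed theory of superpositions of ground states \cite{CMYZ,CD,I1,I2}.

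The second question, put forward for this equation by Ishizuka and Nakanishi \cite{IN}, is how the three sets lie in the space of data. Below the energy of $Q$, the argument of Payne and Sattinger \cite{PS} shows that $\cT$ has no element. Keller \cite{Ke} constructed invariant manifolds near stationary solutions, and Nakanishi and Schlag \cite{NS} classified the undamped dynamics slightly above the energy of $Q$. Near two distant ground states with opposite signs, \cite{IN} shows that $\cT$ consists of two Lipschitz hypersurfaces glued along a manifold of codimension two.

In each of these results, the non-decaying solutions form a thin set. Their proofs start from a list of the possible limits, and no such list is available at large energy. To our knowledge, it has not been known whether $\cT$ can contain an open set, that is, whether \eqref{KG} has a stable behavior other than decay and blow-up. We prove that it does not.

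\subsection{The main result}
Let $e_\kappa$, $\kappa\in\Z_{\ge0}^N$, be the normalized Hermite functions, and let $g_\kappa,g'_\kappa$ be independent standard Gaussian variables. For $s>1+N/2$, the series
\[
 \xi_s:=\sum_\kappa\LR{\kappa}^{-s}(g_\kappa e_\kappa,\ g'_\kappa e_\kappa)
\]
converges almost surely in $\cH^2$.

\begin{theorem}\label{thm:main}
Let $N\in\{2,3\}$ and $\al>0$.
\begin{enumerate}
\item $\cD\cup\cB$ is open and dense in $\cH$.
\item For any $\fy\in\cH^2$, $\e>0$ and $s>1+N/2$, we have $\fy+\e\xi_s\in\cD\cup\cB$ almost surely.
\end{enumerate}
\end{theorem}

Thus generic data, in the sense of both topology and measure, lead to blow-up or to a resolution with no soliton. One step of the proof applies to every global solution.

\begin{theorem}\label{thm:slow}
Let $N\in\{2,3\}$, $\al>0$, and let $u$ be a global solution of \eqref{KG} in $\cH$. There is $C_*\ge1$, depending only on $N,\al$ and a bound for $\|\vec u(0)\|_\cH$, such that
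\[
 \int_0^t\|\dot u(s)\|_2\,ds\le(\log t)^{C_*}\ \text{ for large $t$},\qquad
 \lim_{t\to\infty}\|u(t)\|_{H^1(|x|>(\log t)^{C_*})}=0.
\]
\end{theorem}

\begin{remark}
The identity \eqref{diss} alone gives $o(\sqrt t)$ in place of $(\log t)^{C_*}$. Since the 2-solitons of \cite{CMYZ} separate like $\log t$, the theorem is optimal up to the value of $C_*$.
\end{remark}

For $\al\ge1$, Theorem \ref{thm:main} yields a global version of the picture found in \cite{IN}. Let $\psi_+:=(\LR{x}^{-2},\LR{x}^{-2})$.

\begin{theorem}\label{thm:line}
Let $N\in\{2,3\}$, $\al\ge1$ and $\fy\in\cH^2$. For $h\in\R$, let $u_h$ be the solution of \eqref{KG} with the data $\fy+h\psi_+$. Then either $u_h$ blows up for all but at most one $h$, or there are $h_-<h_+$ such that
\begin{enumerate}
\item $u_h$ is global and decays for $h_-<h<h_+$;
\item $u_{h_\pm}$ is global and $\vec u_{h_\pm}(t)\to\pm(Q(\cdot-z_\pm),0)$ in $\cH$ for some $z_\pm\in\R^N$;
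\item $u_h$ blows up for $h\notin[h_-,h_+]$.
\end{enumerate}
\end{theorem}

In particular, if a global solution with such data converges to none of $0$ and the translates of $\pm Q$, then every other solution on its line blows up.

\subsection{Difficulties and ideas of the proof}
Every non-zero stationary solution is linearly unstable. Accordingly, for a solution from $\cT$, the operator $-\Delta+1-3u(t)^2$ has a negative eigenvalue at each large time. If the soliton resolution were known, the negative eigenvalues would converge and one could use a spectral gap. Without it, we must allow the solution to drift forever along a continuum of multi-solitons, splitting and merging them on the way. Then instability at each time does not imply instability. A simple example is
\begin{equation}\label{toy}
 \dot y_k=\bigl[3\cos(3\log t+\tfrac{2\pi k}3)-1\bigr]y_k,\qquad k=0,1,2.
\end{equation}
One of the three coefficients is always at least $1/2$. They vary at the speed $O(1/t)$, which is the size of the interaction between solitons. Nevertheless all solutions decay exponentially, because $3/\sqrt{10}<1$.

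For the heat equation this scenario is excluded by the maximum principle, on which the known generic and threshold theorems rest \cite{L2,H,Po}. A positive solution passes a small positive amount to each soliton, and it is amplified by whichever is the most unstable at the moment. But for $\al<1$ the fundamental solution of the linear part of \eqref{KG} changes sign. Moreover, radiation then reaches farther than the tails of the eigenfunctions. The coupling between solitons at distance $R$ is exponentially small in $R$, so an approximation by the heat flow with a small error in norm does not determine its sign.

We recover positivity in three steps.

First, we prove that the values of $J$ at bounded $\de$-critical points are covered by $|\log\de|^C$ intervals of length $\de$. This replaces the \L ojasiewicz-Simon inequality \cite{S}, which is not available near non-compact families of multi-solitons. The proof combines the Lyapunov-Schmidt reduction with Yomdin's quantitative Sard theorem \cite{Y}, applied to Taylor polynomials of logarithmic degree as in Donaldson \cite{Do}. The use of such bounds to control the length of gradient trajectories is known in finite dimensions \cite{DK}. We obtain Theorem \ref{thm:slow}, and also intervals $[T,MT]$, with $M$ as large as we like, on which $\dot u$ is smaller than any negative power of the diameter $R$ of the configuration.

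Second, on those intervals we approximate solutions of the linearized equation by polynomials in time. The degree is a power of $R$ and the error is far below $e^{-R}$, in the spirit of exponential adiabatic estimates \cite{Ne}.

Third, we apply Markov's inequality for polynomials separately at each point $x$. It bounds the second time derivative by the size of the solution {\it at that point}, however small it is. In this way the wave flow is compared with a heat flow with a small {\it relative} error. This is the main new estimate (Lemma \ref{lem:pos}). It produces a solution growing at the largest instantaneous rate throughout $[T,MT]$, which for large $M$ outweighs any decay on $[0,T]$.

\subsection{Remaining difficulties}
We do not prove the soliton resolution for the exceptional data in $\cT$. Our argument gives one unstable direction, whereas the excited states and the multi-solitons have several, and positivity does not protect the others from the phenomenon \eqref{toy}. The first two steps use the analyticity of the nonlinearity, so the proof does not cover non-integer powers. In three dimensions, the cubic power is the only analytic one in the energy-subcritical range.

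\subsection{Structure of the paper}
Section \ref{s:basic} collects a priori bounds. Section \ref{s:sard} estimates the almost critical values of $J$, and Section \ref{s:slow} derives Theorem \ref{thm:slow} and the long quiet intervals. Section \ref{s:diff} bounds time differences of high order on those intervals. The core of the paper is Section \ref{s:pos}, on approximate positivity. Theorem \ref{thm:main} is proved in Section \ref{s:inst}, and Theorem \ref{thm:line} in Section \ref{s:line}.

\subsection{Notation}
We write $\|\cdot\|_p$ for the $L^p(\R^N)$ norm, $\LR{\cdot,\cdot}$ for the $L^2$ pairing, $\LR{x}:=(1+|x|^2)^{1/2}$ and $f_\pm:=\max(\pm f,0)$. Positive constants $c,C$ may change at each occurrence. They depend only on $N,\al$ and the bounds $B,b$ introduced below, while $C_u$ may also depend on the solution $u$. In pointwise inequalities, $O_2(\e)$ stands for a function with $L^2$ norm at most $C\e$.

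\section{Basic properties of global solutions}\label{s:basic}
The flow of $\ddot u+2\al\dot u-\Delta u+u=0$ decays like $e^{-\mu t}$ on each $\cH^s$, for some $\mu=\mu(\al)>0$. We refer to the Duhamel formula for it as the {\it free Duhamel formula}. It shows that small solutions of \eqref{KG} decay exponentially. Hence $\cD$ is open, and solutions from $\cT$ stay away from $0$ in $\cH$.

The next bound is due essentially to Cazenave \cite{Ca}; see also \cite{CMY}.

\begin{lemma}\label{lem:bd}
Every global solution satisfies $E(\vec u(t))\ge0$ and $\|\vec u(t)\|_\cH\le B$ for all $t\ge0$, where $B\ge1$ depends only on $N,\al$ and a bound for $\|\vec u(0)\|_\cH$. Consequently, $\cB$ is open.
\end{lemma}
\begin{proof}
The quantity $\cP:=\LR{u,\dot u}+\al\|u\|_2^2$ satisfies
\[
 \dot\cP=3\|\dot u\|_2^2+\|u\|_{H^1}^2-4E(\vec u),\qquad(\p_t+2\al)\|u\|_2^2=2\cP.
\]
By \cite[Lemma 2.2]{IN}, a solution blows up if $\cP>2(1+2\al)E(\vec u)$ at some time. So a global solution has $\cP\le C$, which implies $E(\vec u)\ge0$ and $\|u\|_2\le C$. Then the average of $\cP$ on unit intervals is bounded below. Since $\dot\cP\ge-C$, we get $|\cP|\le C$, and therefore $\int_t^{t+1}\|\vec u\|_\cH^2\le C$. The bound follows from $\p_t\|\vec u\|_\cH^2\le C\|\vec u\|_\cH^4$ by Gronwall's inequality on intervals of length at most $2$. By continuous dependence, it implies that $\cH\setminus\cB$ is closed.
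\end{proof}

From now on $u$ is a global solution and $B$ is a bound as above. Put
\[
 E_\infty(\vec u(0)):=\inf_{t\ge0}E(\vec u(t)),\qquad
 \Theta(t):=e^{-\mu t}+\int_0^te^{-\mu(t-s)}\|\dot u(s)\|_2\,ds.
\]
Then $E_\infty$ is upper semicontinuous on $\cD\cup\cT$, and $\Theta(t)\to0$ by \eqref{diss}.

\begin{lemma}\label{lem:theta}
We have $\|\dot u\|_2+\|J'(u)\|_{H^{-1}}\le C\Theta$. If $\vec u(0)\in\cH^2$, then
\[
 \|\p_t\vec u\|_\cH\le C_u\Theta,\qquad\limsup_{t\to\infty}\|u(t)\|_{H^2}\le C.
\]
\end{lemma}
\begin{proof}
Apply the free Duhamel formula in $\cH^0$ to $\dot u$. The source is $3u^2\dot u$, and $\|u^2\dot u\|_{H^{-1}}\le C\|\dot u\|_2$. Since $J'(u)=-\ddot u-2\al\dot u$, this gives the first estimate.

For data in $\cH^2$, the function $y:=\|\p_t\vec u\|_\cH$ is locally bounded, and $\|u\|_{H^2}\le C(1+y)$ by the equation. Using
\begin{equation}\label{agmon}
 \|f\|_\infty^2\le C\|f\|_{H^1}\|f\|_{H^2},
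\end{equation}
we get $\|u^2\dot u\|_2\le C(1+y)\|\dot u\|_2$. As $\|\dot u\|_2\to0$, the free Duhamel formula in $\cH$ shows first that $y$ is bounded, and then that $y\le C_u\Theta$.
\end{proof}

\section{Almost critical values of the static energy}\label{s:sard}
This section does not involve time. For $B\ge1$ and $\de>0$, let
\[
 \Sigma(B,\de):=\{f\in H^1\mid\|f\|_{H^1}\le B,\ \|J'(f)\|_{H^{-1}}\le\de\}.
\]

\subsection{Localization around the core}
For a small $\e_0=\e_0(B)>0$, define the core of $f$ by
\[
 Z(f):=\{j\in\Z^N\mid\|f\|_{L^2(\square_j)}\ge\e_0\},\qquad\square_j:=j+[0,1]^N.
\]
It has at most $B^2/\e_0^2$ points. The distance to the empty set is $\infty$.

\begin{lemma}\label{lem:loc}
If $\e_0$ is small enough, then for all $f\in\Sigma(B,\de)$ and $r>0$,
\[
 \|f\|_{H^1(\dist(x,Z(f))>r)}\le C(e^{-r/2}+\de).
\]
\end{lemma}
\begin{proof}
Let $\om:=\exp(\frac12\min(\dist(x,Z(f)),r))$ and $g:=\om f$. Since $|\nabla\om|\le\om/2$,
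\[
 \tfrac34\|g\|_{H^1}^2-\int f^2g^2\le\LR{J'(f),\om^2f}\le C\de e^{r/2}\|g\|_{H^1}.
\]
For $j\notin Z(f)$ we have
\[
 \int_{\square_j}f^2g^2\le\|f\|_{L^2(\square_j)}\|f\|_6\|g\|_{L^6(\square_j)}^2\le\tfrac14\|g\|_{H^1(\square_j)}^2
\]
if $\e_0$ is small. On the remaining cubes $\om\le C$, so they contribute at most $C$. Hence $\|g\|_{H^1}\le C(1+\de e^{r/2})$.
\end{proof}

\subsection{Counting the values}
We use the following form of Yomdin's theorem \cite{Y}. For each $d$ there is $C_d$ such that for any real polynomial $P$ on $\R^d$ of degree at most $n$, with $n\ge2$, and any $\de>0$, the set
\begin{equation}\label{yomdin}
 \{P(y)\mid|y|\le1,\ |\nabla P(y)|\le\de\}
\end{equation}
is covered by $n^{C_d}$ intervals of length $\de$. The polynomial dependence on $n$ is proved in \cite[Section 5]{Do}: the set of such $y$ splits into polynomially many pieces, and any two points of a piece are joined by a path of polynomial length on which $|\nabla P|\le2\de$.

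\begin{prop}\label{prop:sard}
For each $B\ge1$ there is $C$ such that for $0<\de<1/C$, the set $J(\Sigma(B,\de))$ is covered by $|\log\de|^C$ intervals of length $\de$.
\end{prop}
\begin{proof}
Call a subset of $\R$ thin if it has such a covering. After enlarging $C$, thinness survives each of the following operations: multiplying $\de$ by a constant, taking an $O(\de)$-neighborhood, adding a bounded number of sets, and taking a union of $|\log\de|^C$ sets.

{\it Step 1: A ball of fixed radius.} We find $\rho=\rho(B)>0$ such that for every $f_0\in\Sigma(B,\de)$, the values of $J$ on $\Sigma(B,\de)\cap\{\|f-f_0\|_{H^1}\le\rho\}$ form a thin set.

With $G:=(1-\Delta)^{-1}$, the gradient of $J$ in $H^1$ is $\nabla J(f)=f-Gf^3$. Its derivative at $f_0$ is $1-A$, where $A:=3Gf_0^2$ is self-adjoint and non-negative on $H^1$. It has the same non-zero spectrum as $3f_0Gf_0$ on $L^2$. Since the convolution kernel of $G$ is in $L^2$, the Hilbert-Schmidt norm of the latter is at most $C\|f_0\|_4^2$. Hence the spectral subspace $Y$ of $A$ for $(1/4,\infty)$ has dimension at most $C$. Let $\Pi$ be the orthogonal projection of $H^1$ onto $Y^\perp$.

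For $y$ and $z$ in the complexifications of $Y$ and $Y^\perp$, consider the polynomial map
\[
 z\mapsto z-\Pi\nabla J(f_0+y+z)=-\Pi\nabla J(f_0)+Az+O(\|y+z\|_{H^1}^2).
\]
If $\rho$ is small, $\de\le\rho$ and $\|y\|_{H^1}<8\rho$, it is a contraction with the factor $1/2$ on the ball $\|z\|_{H^1}\le8\rho$. Its fixed point $z(y)$ is holomorphic, and real for real $y$. Thus $J_0(y):=J(f_0+y+z(y))$ is holomorphic and bounded by $C$ for $\|y\|_{H^1}<8\rho$. By Cauchy's estimates, a Taylor polynomial $P$ of degree $O(|\log\de|)$ approximates $J_0$ within $\de$ in $C^1$ on $\|y\|_{H^1}\le\rho$.

Now let $f=f_0+y+z\in\Sigma(B,\de)$ with $\|y+z\|_{H^1}\le\rho$. The contraction property gives $\|z-z(y)\|_{H^1}\le2\de$. Since $\nabla J_0(y)=\nabla J(f_0+y+z(y))$, we obtain
\[
 |J(f)-P(y)|+|\nabla P(y)|\le C\de.
\]
The claim follows from \eqref{yomdin} after rescaling $y$.

{\it Step 2: Cores of logarithmic size.} Consider those $f\in\Sigma(B,\de)$ whose core lies in $\{|x|\le C'|\log\de|\}$, for a fixed $C'$. There are at most $|\log\de|^C$ possible cores. Fix one of them. By Lemma \ref{lem:loc}, the $H^1$ norm of $f$ is at most $\rho/4$ outside a bounded number of cubes $\square_j$ determined by the core. On each of these cubes, $f$ is $\de$-close in $H^1$ to $Gf^3$, which is bounded in $H^2$. By Rellich's theorem, the functions with this core split into at most $C$ classes of diameter at most $\rho$ in $H^1(\R^N)$. Step 1 applies to each class, so the values of $J$ form a thin set.

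{\it Step 3: General cores.} Let $f\in\Sigma(B,\de)$, $d(x):=\dist(x,Z(f))$ and $r:=2|\log\de|$. The set $\{d<r+2\}$ has a bounded number of components $\Omega_k$, each of diameter at most $Cr$. For $i=1,2$, let $\chi_i:=\min(1,(r+i-d)_+)$, and put $f_k:=1_{\Omega_k}\chi_1f$. Lemma \ref{lem:loc} gives $\|f-\chi_1f\|_{H^1}\le C\de$. Therefore
\[
 J(f)=\sum_kJ(f_k)+O(\de),\qquad J'(f_k)=1_{\Omega_k}\chi_2J'(\chi_1f).
\]
In particular $f_k\in\Sigma(2B,C\de)$. After a translation, each $f_k$ falls under Step 2 with $2B$ in place of $B$. This finishes the proof.
\end{proof}

\section{Slow motion of global solutions}\label{s:slow}
By Lemma \ref{lem:theta} and Proposition \ref{prop:sard}, there is $C_1$ such that for $\de<1/C_1$,
\begin{equation}\label{values}
 \{E(\vec u(t))\mid\Theta(t)\le\de\}\text{ is covered by $|\log\de|^{C_1}$ intervals of length $\de$.}
\end{equation}

\subsection{Length of the path}
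\begin{proof}[Proof of Theorem \ref{thm:slow}]
Since the energy is monotone, \eqref{diss} and \eqref{values} imply
\[
 2\al\int_{\{\Theta\le\de\}}\|\dot u\|_2^2\,dt\le\de|\log\de|^{C_1}.
\]
Summing over dyadic $\de$, and using \eqref{diss} alone where $\Theta$ is not small, we get for $T\ge2$
\[
 \int_{\{\Theta\ge1/T\}}\frac{\|\dot u\|_2^2}{\Theta}\,dt\le C(\log T)^{C_1+1}.
\]
On the complement, $\|\dot u\|_2\le C/T$. Hence by the Schwarz inequality
\[
 \int_0^T\Theta\le C+C\int_0^T\|\dot u\|_2\le C+C\Bigl[(\log T)^{C_1+1}\int_0^T\Theta\Bigr]^{1/2}.
\]
This yields
\begin{equation}\label{length}
 \int_0^T\bigl(\Theta+\|\dot u\|_2\bigr)dt\le C(\log T)^{C_1+1}.
\end{equation}

Next we locate the core. Let $t$ be large and suppose that $\|u(t)\|_{L^2(|x|>r)}\le\e_0/2$. Then $Z(u(t))\subset\{|x|\le r+2\}$, so Lemma \ref{lem:loc} gives $\|u(t)\|_{L^2(|x|>r+r_0)}\le\e_0/4$ for a constant $r_0$. Thus the same hypothesis, with $r+r_0$ in place of $r$, holds at each $t'\ge t$ such that $\int_t^{t'}\|\dot u\|_2\le\e_0/4$. By iteration and \eqref{length},
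\[
 Z(u(t))\subset\{|x|\le C_u+C(\log t)^{C_1+1}\}.
\]
Another use of Lemma \ref{lem:loc} proves the theorem with $C_*=C_1+2$.
\end{proof}

\subsection{Long quiet intervals}
Fix $M\ge3$ and put $M':=32M$. Let $n$ be a large integer and $\de:=\exp(-n^{1/(2C_1)})$. By \eqref{length}, for each $j=n,\dots,2n$ there is $t_j\in[(M')^j,2(M')^j]$ with $\Theta(t_j)\le\de$. By \eqref{values}, the $n+1$ energies at these times lie in at most $\sqrt n$ intervals of length $\de$. As they are monotone in $j$, two consecutive ones differ by at most $\de$, say those at $t_j$ and $t_{j+1}$.

Put $T:=8(M')^j$. Then $[T/4,4MT]\subset[t_j,t_{j+1}]$, so \eqref{diss} gives $\Theta\le C(e^{-\mu T/4}+\sqrt\de)$ on $[T/2,4MT]$. Since $\log T$ is comparable to $n$, we have proved

\begin{lemma}\label{lem:quiet}
For every global solution and every $M\ge3$, there is a sequence of times $T\to\infty$ such that
\[
 \sup_{T/2\le t\le4MT}\Theta(t)\le\exp(-(\log T)^{c}).
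\]
\end{lemma}
We call them the {\it $M$-quiet times}.

\section{Difference estimates in time}\label{s:diff}
In this section and the next, $R$ is a sufficiently large integer, which will bound the size of the configuration. We use the scales
\begin{equation}\label{scales}
 m:=R^9,\qquad\te:=m^{13},\qquad\s:=m^{14},\qquad\ell:=m^{15},\qquad\tau:=m^{19}.
\end{equation}
Since the solutions are not smooth, we measure their slowness by differences. Let $D_hy(t):=y(t)-y(t-h)$. The symbol $D^k$ denotes any product $D_{h_1}\cdots D_{h_k}$ with $h_i\in[0,1]$, and all estimates are uniform in the $h_i$. We have
\[
 D_h(yz)(t)=D_hy(t)\,z(t)+y(t-h)\,D_hz(t).
\]
Thus $D^k$ of a product is a sum over all distributions of the $k$ differences among the factors, each factor being evaluated at a time in $[t-k,t]$. A factor that receives all the differences is evaluated at $t$.

\subsection{The equation with frozen coefficients}
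\begin{lemma}\label{lem:frozen}
Let $L=-\Delta+W(x)$ with $W$ real, $\|W\|_\infty\le C$, and let $\al\le\be\le C$. If $\vec y\in C(I;\cH)$ solves $\ddot y+2\be\dot y+Ly=F$ on $I=[t-\ell,t+\ell]$, then
\[
 \|D^1\vec y(t)\|_\cH\le C\ell^{-1}\sup_I\|\vec y\|_\cH+C\ell\sup_I\|F\|_2.
\]
If $L\ge0$, then the homogeneous flow is bounded on $\cH$, uniformly for positive times.
\end{lemma}
\begin{proof}
The spectral projections of $L$ are uniformly bounded on $L^2$ and $H^1$. On the subspace $L>\al^2/2$, the homogeneous flow decays exponentially in $\cH$. So that part of $\vec y$ is bounded on $[t-1,t]$ by $Ce^{-c\ell}\sup\|\vec y\|_\cH+C\sup\|F\|_2$.

On the complement, $\nu_\pm:=-\be\pm\sqrt{\be^2-L}$ are bounded and self-adjoint, with $\nu_+-\nu_-\ge\al$. The functions $z_\pm:=\dot y-\nu_\mp y$ satisfy $\dot z_\pm=\nu_\pm z_\pm+F$, and $\|z_+\|_2+\|z_-\|_2$ is an equivalent norm for this part of $\vec y$. Integrate from $t-\ell$ where $\nu_\pm\le0$, and from $t+\ell$ where $\nu_\pm>0$. Since $|\nu|e^{-r|\nu|}\le1/r$, we obtain on $[t-1,t]$
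\[
 \|\nu_\pm z_\pm\|_2\le C\ell^{-1}\sup_I\|z_\pm\|_2+C\ell\sup_I\|F\|_2.
\]
The same bound follows for $\dot z_\pm$. If $L\ge0$ then $\nu_\pm\le0$, which gives the last claim.
\end{proof}

\subsection{Slow potentials}
Given $b\ge1$, we say that $V\in C((-\infty,T'];L^\infty(\R^N))$ is {\it slow} if for all $t,t'\le T'$
\begin{enumerate}
\item[(V1)] $0\le V\le b$, $V\le1$ for $|x|\ge R$, and the bottom $\la(t)$ of the spectrum of $-\Delta+1-V(t)$ satisfies $\la(t)\le-1$;
\item[(V2)] $\|V(t)-V(t')\|_\infty\le m^{-50}$ if $|t-t'|\le2\tau$;
\item[(V3)] $\|D^kV(t)\|_3\le m^{-50}k!\,\s^{-k}$ for $1\le k\le m$.
\end{enumerate}

\begin{lemma}\label{lem:V}
Let $\vec u(0)\in\cT\cap\cH^2$, let $T$ be a sufficiently large $M$-quiet time, and put $R:=\lceil(\log T)^{C_*+1}\rceil$. Then there is a slow potential on $(-\infty,3MT]$, bounded in $H^2$ by $C$, such that
\[
 V(t)=3u(T)^2\quad(t\le T),\qquad V(t)=3u(t)^2\quad(t\ge T+\tau).
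\]
The constant $b$ depends only on $N,\al,B$.
\end{lemma}
\begin{proof}
The scales \eqref{scales} are of the size of powers of $\log T$. So Lemmas \ref{lem:theta} and \ref{lem:quiet} give $\|\p_t\vec u\|_\cH\le m^{-200}$ and $\|u\|_{H^2}\le C$ on $[T/2,4MT]$. With $\eta:=m^{-200}\s$, we claim that for $1\le k\le m$
\begin{equation}\label{Dku}
 \|D^k\vec u\|_\cH\le\eta\,k!\,\s^{-k}\quad\text{on }[T/2+2k\ell,\ 4MT-2k\ell].
\end{equation}
This is clear for $k=1$. Assume it up to $k<m$, and let $t_0$ be in the interval for $k+1$. The function $y:=D^ku$ solves
\[
 \ddot y+2\al\dot y+(1-\Delta-3u(t_0)^2)y=D^k(u^3)-3u(t_0)^2y=:F.
\]
Expand $D^k(u^3)$ for $|t-t_0|\le\ell$. The three terms in which one factor receives all the differences add up to $3u(t_0)^2y+O_2(m^{-200}\ell\|y\|_{H^1})$. In each other term, at least two factors receive a difference. The factorials in \eqref{Dku} cancel the denominators of the multinomial coefficients, so these terms add up to $O_2(m^2\eta^2k!\,\s^{-k})$. Hence $\|F\|_2\le m^{-180}\eta\,k!\,\s^{-k}$. Since $C(\ell^{-1}+\ell m^{-180})\le\s^{-1}$, Lemma \ref{lem:frozen} proves \eqref{Dku} for $k+1$.

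Let $\chi$ be the convolution of $1_{[T,\infty)}$ with $m$ copies of $\s^{-1}1_{[0,\s]}$. It increases from $0$ to $1$ on $[T,T+m\s]$, and $|D^k\chi|\le(2/\s)^k\le2k!\,\s^{-k}$ for $k\le m$. Define
\[
 V(t):=3u(T)^2+3\chi(t)\bigl(u(t)^2-u(T)^2\bigr).
\]
By \eqref{Dku}, $\|D^k(u^2)\|_3\le Cm\eta\,k!\,\s^{-k}$. Where a difference of $\chi$ is non-zero, we also have $\|u^2-u(T)^2\|_3\le Cm\eta$. The product rule now gives (V3). By \eqref{agmon}, $\|u(t)-u(t')\|_\infty\le Cm^{-90}$ for $|t-t'|\le3\tau$, which gives (V2).

The bounds on $V$ in (V1) follow from Theorem \ref{thm:slow} and the $H^2$ bound. Finally, $\|u\|_{H^1}$ stays away from $0$ for large $t$, so
\[
 \LR{(1-\Delta-3u^2)u,u}=3\LR{J'(u),u}-2\|u\|_{H^1}^2\le-\tfrac32\|u\|_2^2.
\]
Since $\|V(t)-3u(t)^2\|_\infty\le Cm^{-90}$ for $t\ge T$, we get $\la(t)\le-1$.
\end{proof}

\section{Approximate positivity of the linearized flow}\label{s:pos}
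Let $V$ be any slow potential on $(-\infty,T']$. We study solutions in $\cH$ of
\begin{equation}\label{lin}
 \ddot v+2\al\dot v-\Delta v+v=Vv.
\end{equation}
The largest instantaneous growth rate is
\[
 \nu(t):=-\al+\sqrt{\al^2-\la(t)}\ \ge\ \nu_*:=-\al+\sqrt{\al^2+1}>0.
\]
Fix $t_0\le T'-2\tau$ and put $w(s):=e^{-\nu(t_0)s}v(t_0+s)$. Then
\begin{equation}\label{eqw}
 \ddot w+2\be\dot w+Lw=qw,
\end{equation}
where
\[
 \be:=\al+\nu(t_0),\quad L:=-\Delta+1-\la(t_0)-V(t_0)\ge0,\quad q(s):=V(t_0+s)-V(t_0).
\]
By (V2), the last part of Lemma \ref{lem:frozen} and Gronwall's inequality,
\begin{equation}\label{forward}
 \|\vec w(s)\|_\cH\le C\|\vec w(s')\|_\cH\qquad(-\tau\le s'\le s\le2\tau).
\end{equation}

We will compare $w$ with the heat flow $S_r:=e^{-rL/(2\be)}$. The tool is Markov's inequality \cite{BE} and its immediate consequence: a polynomial $P$ of degree at most $d$, with $d\ge1$, satisfies on any interval $I$
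\begin{equation}\label{markov}
 \sup_I|P'|\le\frac{2d^2}{|I|}\sup_I|P|,\qquad\sup_I|P|\le\frac{8d^2}{|I|}\int_I|P|.
\end{equation}

\subsection{Estimates on the heat flow}
The operators $S_r$ are contractions on $L^2$. If $\Gamma_r$ is the kernel of $e^{r\Delta/(2\be)}$, the kernel $p_r$ of $S_r$ satisfies
\begin{equation}\label{gauss}
 e^{-Cr}\Gamma_r(x-y)\le p_r(x,y)\le e^{Cr}\Gamma_r(x-y).
\end{equation}
In particular $S_1$ is bounded from $L^1$ to $L^2$ and from $L^2$ to $L^\infty$. By (V1), the essential spectrum of $L$ lies in $[1,\infty)$, so there is $\phi>0$ with $L\phi=0$ and $\|\phi\|_2=1$. Put
\[
 a(f):=\int_{|x|<2R}f\,dx,\qquad\Omega:=\{|x|<R^3\}.
\]

\begin{lemma}\label{lem:heat}
We have $a(\phi)\ge c$ and $\|e^{(|x|-R)_+/2}\phi\|_2\le C$. For $0\le f\in L^2$,
\begin{align}
 &a(S_\tau f)\ge e^{-CR^2}a(f),\qquad S_\tau f\ge e^{-CR^6}a(f)\ \text{ on }\Omega,\label{h1}\\
 &\|S_\tau f\|_\infty\le C\|f\|_2,\qquad\|S_\tau f\|_{L^2(\Omega^c)}\le e^{-R^3/3}\|f\|_2,\label{h2}\\
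 &\|S_\tau f\|_2\le e^{CR^6}a(S_\tau f)+e^{-R^3/3}\|f\|_2.\label{h3}
\end{align}
\end{lemma}
\begin{proof}
For $\rho>0$, let $\om:=\exp(\frac12\min((|x|-R)_+,\rho))$ and $y:=S_rf$. By (V1),
\[
 \be\,\p_r\|\om y\|_2^2\le-\int\bigl(\tfrac34-\la(t_0)-V(t_0)\bigr)\om^2y^2\le-\tfrac34\|\om y\|_2^2+b\|f\|_2^2.
\]
Hence $\|\om S_rf\|_2^2\le(e^{\rho-cr}+C)\|f\|_2^2$. With $\rho=R^3$ we get \eqref{h2}, also for $S_{\tau-1}$. With $f=\phi$, letting $r\to\infty$ and then $\rho\to\infty$, we get the weighted bound on $\phi$. Since $\|\phi\|_\infty\le C$, it implies $a(\phi)\ge c$.

Let $\zeta$ be the indicator function of $\{|x|<2R\}$. By the spectral theorem, $\LR{S_{\tau-2}\zeta,\zeta}\ge a(\phi)^2\ge c$. Writing $S_\tau=S_1S_{\tau-2}S_1$ and using \eqref{gauss}, we obtain
\[
 p_\tau(x,y)\ge\exp\bigl(-C(|x|^2+|y|^2+R^2)\bigr),
\]
which implies \eqref{h1}. For \eqref{h3}, let $y:=S_{\tau-1}f$. Then $\|S_1y\|_2\le C\|y\|_{L^1(\Omega)}+\|y\|_{L^2(\Omega^c)}$, while $a(S_1y)\ge e^{-CR^6}\|y\|_{L^1(\Omega)}$ by \eqref{gauss}.
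\end{proof}

The next lemma is a Harnack inequality in time. It requires no spectral gap, which matters because the gap above $\phi$ may be exponentially small in $R$.

\begin{lemma}\label{lem:harnack}
If $|h|\le m^{-5}\tau$ and $0\le f\in L^2$, then
\[
 S_{\tau+h}f\le CS_\tau f+O_2(e^{-m/2}\|f\|_2).
\]
\end{lemma}
\begin{proof}
Let $I:=\{|r-\tau/2|\le\tau/16\}$. For polynomials $P_1,P_2$ of degree at most $m$,
\begin{equation}\label{shift}
 \int_I|P_1(r)P_2(r+h)|\,dr\le C\int_I|P_1(r)P_2(r)|\,dr.
\end{equation}
Indeed, assume $P_2\ne0$, and let $I'\subset I$ be the set of points within $m^{-4}\tau$ of a complex zero of $P_2$. Outside $I'$, factorization gives $|P_2(r+h)|\le(1+1/m)^m|P_2(r)|$. Since $|I'|\le2m^{-3}\tau$, the second inequality in \eqref{markov} shows that $I'$ carries at most the fraction $C/m$ of the left side. This proves \eqref{shift}.

The function $p_r(x,y)=\LR{S_{r-2}p_1(x,\cdot),p_1(y,\cdot)}$ is holomorphic in $r$ and bounded by $C$ for $\operatorname{Re}r>2$. So its Taylor polynomial of degree $m$ at $\tau/2$ approximates it within $Ce^{-m}$ for $|r-\tau/2|\le\tau/8$. Thus \eqref{shift} yields, for all $x,y,z$,
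\[
 \frac1{|I|}\int_Ip_{\tau-r}(x,y)p_{r+h}(y,z)\,dr\le\frac C{|I|}\int_Ip_{\tau-r}(x,y)p_r(y,z)\,dr+Ce^{-m}.
\]
Multiply by $f(z)$ and integrate over the region $|x-y|\le\tau^2$, $|y-z|\le\tau^2$. By the semigroup law, the right side is at most $CS_\tau f+O_2(\tau^{4N}e^{-m}\|f\|_2)$. The left side is $S_{\tau+h}f$ minus the contribution of the omitted region, which is $O_2(e^{-\tau}\|f\|_2)$ by \eqref{gauss} and Young's inequality.
\end{proof}

\subsection{Approximation by polynomials in time}
\begin{lemma}\label{lem:poly}
Let $w$ solve \eqref{eqw} with $\|\vec w\|_\cH\le1$ on $[-\tau/2,2\tau]$. On each interval of length $\te$ in $[0,\tau]$, there is a polynomial $P(s)$ of degree at most $m$, with coefficients in $L^2$, such that
\[
 \|w-P\|_2+\|\dot w-\dot P\|_2\le e^{-2m}.
\]
\end{lemma}
\begin{proof}
First, $\|D^k\vec w\|_\cH\le k!\,\s^{-k}$ on $[-\tau/2+2k\ell,\,2\tau-2k\ell]$ for $0\le k\le m$. Indeed, if this holds up to $k$, then (V2), (V3) and $H^1\subset L^6$ give $\|D^k(qw)\|_2\le Cm^{-49}k!\,\s^{-k}$ within distance $\ell$ of the next interval. Lemma \ref{lem:frozen} applied to $D^kw$ proves the bound for $k+1$.

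Let $Ay(s):=\int_0^1y(s-h)\,dh$, so that $\p_sA=D_1$ and $1-A=\int_0^1D_h\,dh$. Write
\[
 \dot w=\sum_{j=0}^{2m}\binom{2m}jA^j(1-A)^{2m-j}\dot w=y_1+y_2,
\]
where $y_1$ collects the terms with $j\ge m$. Each term of $\p_s^my_1$ and of $y_2$ contains $m$ differences. Hence both are bounded in $L^2$ by $9^mm!\,\s^{-m}$ on $[0,\tau]$. On an interval of length $\te$, a Taylor polynomial of $y_1$ of degree $m-1$ therefore approximates $\dot w$ within
\[
 (9\te/\s)^m+(9m/\s)^m\le2(9/m)^m.
\]
A primitive of that polynomial is the desired $P$.
\end{proof}

\subsection{Pointwise comparison with the heat flow}
Let $w$ be as in Lemma \ref{lem:poly}. We first work on $[0,\te]$, writing $w=P+z$ with the above polynomial. By \eqref{eqw},
\[
 w(s)=S_sw(0)+\frac1{2\be}\int_0^sS_{s-s'}(qw-\ddot w)(s')\,ds'.
\]
The contribution of $\ddot z$ is $O_2(me^{-2m})$. To see this, note that $\|\ddot z\|_{H^{-1}}\le C$ by \eqref{eqw} and \eqref{markov}, and that $\|S_r\|_{H^{-1}\to L^2}\le Cr^{-1/2}$ for $r\le1$. So the part with $s-s'\le e^{-4m}$ is $O_2(e^{-2m})$. In the other part we integrate by parts once, and use $\|\dot z\|_2\le e^{-2m}$ and $\|\p_rS_r\|_{L^2\to L^2}\le1/r$. Thus
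\[
 P(s)=S_sw(0)+\frac1{2\be}\int_0^sS_{s-s'}(qP-\ddot P)(s')\,ds'+O_2(me^{-2m}).
\]
Define
\[
 P^*(x):=\max_{0\le s\le\te}|P(s,x)|,\qquad\cK:=\frac1\te\int_0^\te S_r\,dr.
\]
For each fixed $x$, \eqref{markov} and (V2) give $|qP-\ddot P|\le Cm^4\te^{-2}P^*$. Since $S_r$ preserves positivity,
\begin{equation}\label{Pcomp}
 |P(s)-S_sw(0)|\le Cm^4\te^{-1}\cK P^*+O_2(me^{-2m}).
\end{equation}
Averaging in $s$ and using the second inequality in \eqref{markov}, we get
\[
 P^*\le Cm^2\cK|w(0)|+\epsilon\cK P^*+O_2(m^3e^{-2m}),\qquad\epsilon:=Cm^6/\te=Cm^{-7}.
\]
The operator $\cK$ preserves positivity and has norm at most $1$ on $L^2$. So we may solve this inequality by the Neumann series and insert the result in \eqref{Pcomp}. For $0\le s\le\te$, this gives
\begin{equation}\label{onestep}
 |w(s)-S_sw(0)|\le\cE|w(0)|+O_2(e^{-3m/2}),\qquad\cE:=\sum_{k\ge1}\epsilon^k\cK^{k+1}.
\end{equation}

The same estimate holds on each of the $n:=\tau/\te=m^6$ intervals $[j\te,(j+1)\te]$. Note that $n\epsilon\le C/m$, so $\|S_\te+\cE\|^n\le(1-\epsilon)^{-n}\le2$. By induction on $j$, we obtain $\|w(s)\|_2\le2\|w(0)\|_2+e^{-m}$ on $[0,\tau]$, and
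\[
 |w(\tau)-S_\tau w(0)|\le\bigl[(S_\te+\cE)^n-S_\tau\bigr]|w(0)|+O_2(e^{-m}).
\]
Expand the operator in powers of $\epsilon$:
\[
 (S_\te+\cE)^n-S_\tau=\sum_{k\ge1}\epsilon^k\int S_r\,d\mu_k(r).
\]
Here $\mu_k$ is a positive measure of mass $\binom{n+k-1}k\le n^k$. It is supported in $|r-\tau|\le k\te$, because replacing a factor $S_\te$ with $\epsilon^i\cK^{i+1}$ changes the total time by at most $i\te$. The terms with $k>m$ have total norm at most $2(C/m)^m$. For $k\le m$ we have $k\te\le m^{-5}\tau$, so Lemma \ref{lem:harnack} bounds their total contribution by $(C/m)S_\tau|w(0)|+O_2(e^{-m/2})$. We have proved

\begin{lemma}\label{lem:pos}
Let $w$ solve \eqref{eqw} with $\|\vec w\|_\cH\le1$ on $[-\tau/2,2\tau]$. Then
\begin{gather*}
 |w(\tau)-S_\tau w(0)|\le\tfrac12S_\tau|w(0)|+O_2(e^{-m/2}),\\
 \sup_{0\le s\le\tau}\|w(s)\|_2\le2\|w(0)\|_2+e^{-m}.
\end{gather*}
\end{lemma}

\subsection{Growth at the largest rate}
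\begin{prop}\label{prop:growth}
Let $V$ be slow on $(-\infty,T']$. Every solution of \eqref{lin} satisfies, for $s\le t\le T'-2\tau$,
\begin{equation}\label{upper}
 \|\vec v(t)\|_\cH\le C\exp\Bigl(\int_s^t\nu+C\,\frac{t-s}\tau\Bigr)\|\vec v(s)\|_\cH.
\end{equation}
Suppose that $V$ is independent of $t$ for $t\le T$, and let $v$ be the solution equal to $e^{\nu(T)(t-T)}\phi$ for $t\le T$, where $\phi$ corresponds to $t_0=T$. Then, for $j\ge0$ and $t_j:=T+j\tau\le T'-2\tau$,
\begin{equation}\label{lower}
 \|v(t_j)\|_2\ge\exp\Bigl(\int_T^{t_j}\nu-C(j+1)R^2\Bigr).
\end{equation}
\end{prop}
\begin{proof}
By (V2), $\nu$ varies by less than $1/\tau$ on each interval of length $\tau$. So \eqref{upper} follows by iterating \eqref{forward}.

Let $\nu_j:=\nu(t_j)$ and $a_j:=a(v(t_j)_+)$. We prove by induction that $a_j>0$ and
\begin{equation}\label{cone}
\begin{gathered}
 \|v(t_j)_-\|_2\le e^{-R^7}a_j,\qquad\|v(t_j)\|_2\le e^{R^7}a_j,\\
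 e^{\nu_j\tau/2}\|\vec v(t_j-\tau/2)\|_\cH\le e^{R^8}a_j.
\end{gathered}
\end{equation}
For $j=0$ this holds because $a_0=a(\phi)\ge c$. Assume it for $j$, normalize $v$ so that $a_j=1$, and take $t_0=t_j$ in \eqref{eqw}. By \eqref{forward}, $\|\vec w\|_\cH\le Ce^{R^8}$ on $[-\tau/2,2\tau]$. Put $f:=w(0)$. Since $m=R^9$, Lemma \ref{lem:pos} gives
\begin{align*}
 w(\tau)&\ge\tfrac12S_\tau f_+-\tfrac32S_\tau f_--O_2(e^{-m/3}),\\
 |w(\tau)|&\le\tfrac32S_\tau|f|+O_2(e^{-m/3}).
\end{align*}
On $\Omega$ we have $S_\tau f_+\ge e^{-CR^6}$ and $S_\tau f_-\le Ce^{-R^7}$, by \eqref{h1} and \eqref{h2}. Hence $w(\tau)\ge\frac13S_\tau|f|-O_2(e^{-m/3})$ on $\Omega$, and so
\begin{equation}\label{aprime}
 a':=a(w(\tau)_+)\ge\tfrac14a(S_\tau|f|)\ge e^{-CR^2}.
\end{equation}
Using \eqref{h2} outside $\Omega$, and then \eqref{h3}, we obtain
\begin{align*}
 \|w(\tau)_-\|_2&\le Ce^{-R^3/3}e^{-R^7}+Ce^{-m/3}\le e^{-R^7}a',\\
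 \|w(\tau)\|_2&\le e^{CR^6}a'+Ce^{-R^3/3}e^{R^7}+Ce^{-m/3}\le e^{R^7}a'.
\end{align*}
Since $a_{j+1}=e^{\nu_j\tau}a'$, these are the first two bounds in \eqref{cone} for $j+1$.

For the third one, Lemma \ref{lem:pos} gives $\|w\|_2\le3e^{R^7}$ on $[0,\tau]$. Apply the free Duhamel formula to \eqref{lin} on $[t_j,t_j+\tau/2]$. As $V$ is bounded,
\[
 e^{-\nu_j\tau/2}\|\vec v(t_j+\tau/2)\|_\cH\le Ce^{-\mu\tau/2}e^{R^8}+Ce^{R^7}\le Ce^{R^7}.
\]
Together with \eqref{aprime} and $|\nu_{j+1}-\nu_j|\tau\le1$, this closes the induction.

Without the normalization, \eqref{aprime} reads $a_{j+1}\ge e^{\nu_j\tau-CR^2}a_j$. Since $a_j\le CR^{N/2}\|v(t_j)\|_2$, we get \eqref{lower}.
\end{proof}

\section{Instability of non-decaying solutions}\label{s:inst}
Let $\fy=\vec u(0)\in\cT\cap\cH^2$, and let $U(t,s)$ be the flow on $\cH$ of \eqref{lin} with $V=3u^2$. For all $s,t\ge0$,
\begin{equation}\label{crude}
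 \|U(t,s)\|\le Ce^{C|t-s|}.
\end{equation}
We first fix a large $M$, and then let $T$ be a large $M$-quiet time. Take $V$ from Lemma \ref{lem:V} and $v$ from Proposition \ref{prop:growth}. Choose $T_2\in[MT,2MT]$ of the form $T+j\tau$, and put
\[
 T_1:=T+\tau,\qquad\Phi(t):=\int_{T_1}^t\nu,\qquad\psi_T:=U(0,T_1)\vec v(T_1).
\]
Then $\Phi(T_2)\ge\nu_*(M-2)T$. Since $\tau=o(T)$ and $R^2=o(\tau)$, Proposition \ref{prop:growth} and \eqref{crude} give
\begin{gather}
 \|U(t,s)\|\le Ce^{\frac54(\Phi(t)-\Phi(s))}\qquad(T_1\le s\le t\le T_2),\label{U1}\\
 \|U(T_2,0)\|\le e^{\Phi(T_2)+CT},\qquad\|U(T_2,0)\psi_T\|_\cH\ge e^{\Phi(T_2)-T},\label{U2}
\end{gather}
and $\|\psi_T\|_\cH\le e^{CT}$. The constants do not depend on $M$. Hence, for large $M$, the vector $\psi=\psi_T$ satisfies
\begin{equation}\label{good}
 \|U(T_2,0)\psi\|_\cH\ge e^{\frac78\Phi(T_2)}\|\psi\|_\cH.
\end{equation}

\subsection{Loss of energy}
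The passage from linear growth to nonlinear instability follows the usual scheme (cf.~\cite{GS}). The point is that the resulting loss of energy is uniform.

\begin{lemma}\label{lem:drop}
There are $c_B>0$ and $M_B\ge3$, depending only on $N,\al,B$, with the following property. Let $M\ge M_B$, let $T$ be a sufficiently large $M$-quiet time, and let $\psi$ be a unit vector satisfying \eqref{good}. Then there is $h_*\in(0,e^{-T}]$ such that for each $h\in[h_*/2,h_*]$, the solution $u_h$ with the data $\fy+h\psi$ has energy at most $E_\infty(\fy)-c_B$ at some time of its existence.
\end{lemma}
\begin{proof}
Let $\vec y(t):=U(t,0)\psi$, and let $\Lambda$ be the maximum of $e^{-\frac34\Phi}\|\vec y\|_\cH$ on $[T_1,T_2]$, attained at $t_*$. By \eqref{good},
\[
 \log\Lambda\ge\nu_*(M-2)T/8.
\]
In view of \eqref{crude}, this forces $t_*\ge3T$ for large $M$. With a small constant $\rho>0$, put
\[
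 X(t):=\rho\,e^{\frac34(\Phi(t)-\Phi(t_*))},\qquad h_*:=\frac\rho{\|\vec y(t_*)\|_\cH}=\frac{X(T_1)}\Lambda.
\]
Then $h\|\vec y\|_\cH\le X$ on $[T_1,t_*]$.

The remainder $z:=u_h-u-hy$ solves the linearized equation with zero data and with the source $O_2(\|u_h-u\|_{H^1}^2)$, as long as $\|u_h-u\|_{H^1}\le1$. Gronwall's inequality on $[0,T_1]$ gives, for large $M$,
\[
 \|\vec u_h(T_1)-\vec u(T_1)\|_\cH\le he^{CT}\le e^{-T},\qquad\|\vec z(T_1)\|_\cH\le h^2e^{CT}\le X(T_1)^2.
\]
On $[T_1,t_*]$, as long as $\|\vec z\|_\cH\le X$, we obtain from \eqref{U1}
\[
 \|\vec z(t)\|_\cH\le Ce^{\frac54\Phi(t)}X(T_1)^2+C\int_{T_1}^te^{\frac54(\Phi(t)-\Phi(s))}X(s)^2ds\le CX(t)^2.
\]
So for small $\rho$, the solution $u_h$ exists up to $t_*$, and $\|\vec z\|_\cH\le C\rho^2$ on $[T_1,t_*]$.

Let $I:=[t_*-K,t_*]$ and $d:=\|h_*\dot y\|_{L^2(I\times\R^N)}$. The norm of $h_*\vec y(t_*-K)$ is at most $\rho e^{-3\nu_*K/4}$, and therefore $\|h_*y\|_2\le\rho e^{-3\nu_*K/4}+\sqrt K d$ on $I$. By the free Duhamel formula,
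\[
 \rho=\|h_*\vec y(t_*)\|_\cH\le C\bigl(\rho e^{-3\nu_*K/4}+\sqrt Kd\bigr).
\]
Fixing a large $K$, we get $d\ge c\rho$. Hence
\[
 \|\dot u_h\|_{L^2(I\times\R^N)}\ge c\rho/2-C\rho^2-o(1)\qquad(T\to\infty).
\]
Now fix a small $\rho$. Since $E(\vec u_h(T_1))=E_\infty(\fy)+o(1)$, the claim follows from \eqref{diss}.
\end{proof}

\subsection{Density of decay and blow-up}
\begin{proof}[Proof of Theorem \ref{thm:main}{\rm(1)}]
The openness was shown in Section \ref{s:basic}. Suppose that $\cT$ contains an open ball $\mathcal O$. By Lemma \ref{lem:bd}, all solutions from $\mathcal O$ have a common bound $B$, and $E_0:=\inf_{\mathcal O}E_\infty\ge0$. By the upper semicontinuity, there is $\fy\in\mathcal O\cap\cH^2$ with $E_\infty(\fy)<E_0+c_B$. Lemma \ref{lem:drop} with $\psi=\psi_T/\|\psi_T\|_\cH$ and large $T$ gives a point of $\mathcal O$ where $E_\infty<E_0$. This is a contradiction.
\end{proof}

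\subsection{Random initial data}
We check that a random direction satisfies \eqref{good}.

\begin{lemma}\label{lem:random}
Let $\fy\in\cT\cap\cH^2$ and $s'>1+N/2$. If $M$ is large enough, then almost surely $\psi=\xi_{s'}$ satisfies \eqref{good} for infinitely many $M$-quiet times.
\end{lemma}
\begin{proof}
Here the constants may depend on $u$ and $s'$, but not on $M$ or $T$. Consider the norm $\|\psi\|_*:=\|\psi\|_{\cH^2}+\|\LR{x}^2\psi\|_\cH$. By Lemma \ref{lem:heat} and $L\phi=0$, we have $\|\vec v(T)\|_*\le R^C$. For potentials bounded in $H^2$, this norm grows at most exponentially under \eqref{lin}, in both time directions. Hence $\|\psi_T\|_*\le e^{CT}$.

Since the $e_\kappa$ are the eigenfunctions of $-\Delta+|x|^2$, truncating the Hermite expansion of $\psi_T$ to $|\kappa|\le n$ changes it by at most $Cn^{-1/2}\|\psi_T\|_*$ in $\cH$. By \eqref{U2}, for some $n\le e^{CT}$ the image of the truncation under $U(T_2,0)$ has norm at least $\frac12e^{\Phi(T_2)-T}$. The number of its terms and their coefficients are at most $e^{CT}$. So for some $|\kappa|\le e^{CT}$, one of the vectors $\vec e=(e_\kappa,0)$ and $\vec e=(0,e_\kappa)$ satisfies
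\[
 \LR{\kappa}^{-s'}\|U(T_2,0)\vec e\,\|_\cH\ge e^{\Phi(T_2)-C_2T},
\]
for a constant $C_2$. Freeze all the Gaussian variables except the one in front of $\vec e$. The values of that variable for which
\[
 \|U(T_2,0)\xi_{s'}\|_\cH\le e^{\Phi(T_2)-(C_2+1)T}
\]
form an interval of length at most $2e^{-T}$. If $\nu_*(M-2)/8\ge C_2+2$, the probability of \eqref{good} therefore tends to $1$ as $T\to\infty$. This implies the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}{\rm(2)}]
Let $\gamma$ be the law of the random data. The set $\cT\cap\cH^2$ is covered by countably many Borel subsets $\mathcal A$, on each of which the solutions have a common bound $B$ and $E_\infty$ takes values in an interval $[E_0,E_0+c_B)$. It suffices to show $\gamma(\mathcal A)=0$.

By Lemmas \ref{lem:drop} and \ref{lem:random}, for each $\fy\in\mathcal A$ and almost every sample $\psi$ of $\xi_{s+2}$,
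\begin{equation}\label{density}
 \text{$0$ is not a Lebesgue density point of }\{h\in\R\mid\fy+h\psi\in\mathcal A\}.
\end{equation}
This is a Borel condition on $(\fy,\psi)$. Moreover, $\xi_{s+2}$ belongs almost surely to the Cameron-Martin space of $\gamma$, because $\sum_\kappa\LR{\kappa}^{-4}<\infty$. By Fubini's theorem, we can fix one $\psi$ in that space such that the set $\mathcal A'$ of those $\fy\in\mathcal A$ satisfying \eqref{density} has $\gamma(\mathcal A')=\gamma(\mathcal A)$.

By the Lebesgue density theorem, $\mathcal A'$ meets each line parallel to $\psi$ in a null set. Hence $\gamma(\mathcal A'-h\psi)=0$ for almost every $h$. The Cameron-Martin theorem then gives $\gamma(\mathcal A')=0$.
\end{proof}

\section{Classification along lines for strong damping}\label{s:line}
In this section $\al\ge1$. Then the equation has an exact comparison principle, which comes from the classical positivity of the wave propagator for $N\le3$. We combine it with Theorem \ref{thm:main} to prove Theorem \ref{thm:line}.

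\subsection{Comparison of solutions}
Write $\fy\preceq\fy'$ if $\fy'-\fy=(f,g)$ is of class $C^1\times C^0$ and
\[
 f\ge0,\qquad g+\al f\ge|\nabla f|.
\]
For the corresponding solutions, $y:=e^{\al t}(u'-u)$ solves
\[
 \ddot y-\Delta y=\bigl(\al^2-1+u^2+uu'+(u')^2\bigr)y,\qquad\vec y(0)=(f,g+\al f).
\]
The free wave with these data is non-negative, by Kirchhoff's formula and by descent for $N=2$. The potential is non-negative and bounded from $H^1$ to $L^2$. So the Picard iteration gives $u\le u'$ as long as both exist.

If $\fy^-\preceq\fy\preceq\fy^+$, it follows that $\|u\|_6\le\|u^-\|_6+\|u^+\|_6$. By the free Duhamel formula, $u$ is global if both $u^\pm$ are global, and $u$ decays if both $u^\pm$ decay.

\subsection{The interval of global solutions}
Let $I$ be the set of $h$ for which $u_h$ is global. It is an interval because $0\preceq\psi_+$. It is compact by Lemma \ref{lem:bd}, since $E(\fy+h\psi_+)\to-\infty$ as $|h|\to\infty$. We may assume that $I=[h_-,h_+]$ with $h_-<h_+$.

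Let $[h-2\de,h+2\de]\subset I$ with $\de>0$, and put $\fy':=\fy+h\psi_+$. For large $s$, the series $\xi_s$ converges almost surely in the norm
\[
 \sup_x\LR{x}^2(|f|+|\nabla f|+|g|),
\]
because the norms of the Hermite functions grow polynomially. By Theorem \ref{thm:main}(2) with small $\e$, there is a sample $\xi$ of $\e\xi_s$, with this norm at most $\de$, such that neither of $\fy'\pm\de\psi_++\xi$ is in $\cT$. Since $|\nabla\LR{x}^{-2}|\le\LR{x}^{-2}$, we have $0\preceq\de\psi_+\pm\xi$. Therefore
\[
 \fy'-2\de\psi_+\ \preceq\ \fy'-\de\psi_++\xi\ \preceq\ \fy'\ \preceq\ \fy'+\de\psi_++\xi\ \preceq\ \fy'+2\de\psi_+.
\]
The second and the fourth data give global solutions, so they belong to $\cD$. Hence $\fy'\in\cD$.

\subsection{The endpoints}
Let $u:=u_{h_+}$. It does not decay, since $\cD$ is open. It lies above a decaying solution, so $\|u(t)_-\|_2\to0$. By Lemma \ref{lem:theta} and the decomposition of bounded Palais-Smale sequences \cite{L1,F}, there are $t_n\to\infty$ and $K\ge1$ non-zero stationary solutions $\phi_k$ such that
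\[
 \vec u(t_n)=\sum_{k=1}^K(\phi_k(\cdot-z_{k,n}),0)+o(1)\ \text{ in }\cH,\qquad|z_{j,n}-z_{k,n}|\to\infty\quad(j\ne k).
\]
Each $\phi_k$ is a weak limit of translates of $u(t_n)$, so it is non-negative. By \cite{GNN,Kw} it is a translate of $Q$.

C\^ote and Du \cite[Theorem 1.12]{CD} proved that such a decomposition into $K\ge2$ ground states of the same sign is impossible, even along a sequence of times. Thus $K=1$. C\^ote and Yuan \cite[Theorem 1.4]{CY} proved that a solution approaching translates of a non-degenerate stationary solution, such as $Q$, along a sequence of times converges to one fixed translate. Hence $\vec u(t)\to(Q(\cdot-z_+),0)$. The endpoint $h_-$ is treated by the symmetry $u\mapsto-u$, and Theorem \ref{thm:line} is proved. \qed

\end{document}
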